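\documentclass[12pt, reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{introtheo}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exam}[theo]{Example}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\SU}{\mathrm{SU}}

\title{Delocalization of random edge colorings}
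\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study uniformly random proper edge colorings of the honeycomb and of the square grid. The first of these is the four-state Potts antiferromagnet on the triangular lattice at zero temperature. Starting from the local formula for turning numbers that underlies the quantum $n$-dimer model, we prove that the height function is delocalized. As a consequence, on both lattices the infinite-volume limit of cylinders has no long-range color order and has infinite correlation length, as predicted in the physics literature.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper applies a tool from quantum topology to a question in statistical mechanics. The tool is the local formula for turning numbers behind the quantum $n$-dimer model of Douglas, Kenyon, Ovenhouse, Panitch, and Tata \cite{DKOPT}. The question is whether entropy alone makes a random edge coloring of the honeycomb, or of the square grid, settle into an ordered pattern of colors. For the limit of large cylinders, we show that it does not.

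\subsection{Edge colorings}

A proper edge $n$-coloring of an $n$-regular graph gives the $n$ edges at every vertex $n$ different colors. On the honeycomb, where $n=3$, the uniform measure goes by several names. It is the zero-temperature Potts antiferromagnet with three states on the kagome lattice, and with four states on the triangular lattice. The edges of two given colors form the loop $O(2)$ model with edge weight $x=\infty$; see \cite{PS}.

Baxter \cite{Baxter} computed the entropy in 1970. The model has a height function, and it has long been predicted that the height is delocalized, so that color correlations tend to zero, but only as a power \cite{HR, KH2, MN}. Kondev and Henley \cite{KH1} made the same prediction for edge $4$-colorings of the square grid. The matter depends on the lattice, since $4$-colorings of some other Eulerian triangulations appear to order \cite{DHJSS}.

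Delocalization is known for related models with scalar heights. These include vertex $3$-colorings of the square grid \cite{CPST, DHLRR}, and the loop $O(2)$ model at $x=1/\sqrt2$ \cite{DGPS}, at $x=1$ \cite{GM}, and in between \cite{GL}. On this interval there are also extensions to loop weights in $[1,2]$ \cite{GHZ} and a Gaussian free field limit \cite{OpenAI}. The delocalization proofs rest on positive association, which is not known for $x>1$. At $x=\infty$, Glazman and Rey \cite{GR} studied loop weight $1$, which is the dimer model. To our knowledge, neither delocalization nor the absence of order has been proved for either edge coloring model.

\subsection{The quantum trace}

In \cite{DKOPT}, the quantum trace of a planar web is written as a sum, over edge colorings, of powers of $q$. The exponent can be read as a sum of local contributions at the vertices, or as a sum of winding numbers of loops (see also \cite{BKW, MOY}). Differentiating at $q=1$ therefore converts a count of loops into a correlation of local quantities. This is how \cite{DKOPT} computes the density of double dimer loops.

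We apply the same principle to each pair of colors. Let $R_{ij}$ be the total turning number of the loops formed by colors $i$ and $j$. For a proper coloring, the local formula shows that $\sum_jR_{ij}=0$. On the other hand, a small loop of turning number $+1$ raises the height inside it. If the height were localized, $\sum_jR_{ij}$ would thus be correlated with the height, which is absurd. Most of the paper is spent making this argument rigorous without any assumption on the tails of loop sizes.

\subsection{Finite graphs}

(Full definitions are in Section \ref{sec:prelim}.) Let $n=3$ or $4$. We call a bipartite $n$-regular graph on the sphere \emph{convex} if its faces have length at most $6$ (for $n=3$) or at most $4$ (for $n=4$). Away from at most six faces, such a graph is locally the honeycomb or the square grid. A \emph{mirror} is a circle of reflection symmetry which avoids the vertices. The main examples are long cylinders with a cap at each end.

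Let $h_{12}$ be the integer-valued function on faces whose level lines are the loops of colors $1$ and $2$ in a uniformly random coloring. Suppose that a mirror passes through $W$ faces. Choose a uniformly random segment of $r\le W$ consecutive faces along it, and let $x,y$ be independent uniform faces of that segment.

\begin{introtheo}\label{theo:deloc}
For all $L\ge0$ and $\epsilon>0$ there is an $r_0$ such that, for every convex graph with a mirror of length $W\ge r\ge r_0$,
$$
\P\big(|h_{12}(x)-h_{12}(y)|\le L\big)\le\epsilon.
$$
\end{introtheo}

For the variance we also obtain a rate.

\begin{introtheo}\label{theo:rate}
There is a $c>0$ such that, for every convex graph with a mirror of length $W$ and all $2\le r\le W/2$,
$$
\E\big(h_{12}(x)-h_{12}(y)\big)^2\ge c(\log r)^{1/7}.
$$
\end{introtheo}

\subsection{The infinite lattices}

Let $\mu$ be any translation-invariant Gibbs measure obtained from capped cylinders by sending first the length and then the circumference to infinity, as in Section \ref{sec:examples}. Write $\omega(e)$ for the color of an edge $e$. For $n=3$, write $\sigma$ for the associated $4$-coloring of the triangular lattice.

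\begin{introtheo}\label{theo:lattice}
The following hold on the honeycomb and on the square grid.
\begin{enumerate}
\item \emph{(Delocalization.)} For every $L$, the average of $\mu(|h_{12}(x)-h_{12}(y)|\le L)$ over faces $x,y$ in $[-r,r]^2$ tends to $0$ as $r\to\infty$. The average variance of $h_{12}(x)-h_{12}(y)$ over a horizontal segment of $r$ faces is at least $c(\log r)^{1/7}$.
\item \emph{(No long-range order.)} The average of $|\mu(\omega(e)=\omega(e'))-\frac1n|$ over edges $e,e'$ in $[-r,r]^2$ tends to $0$. For $n=3$, so does the average of $|\mu(\sigma(x)=\sigma(y))-\frac14|$.
\item \emph{(Infinite correlation length.)} For every $\alpha>0$,
$$
\max_e\sum_{e'}\mathrm{dist}(e,e')^\alpha\,\big|\mu(\omega(e)=\omega(e'))-\tfrac1n\big|=\infty.
$$
\end{enumerate}
\end{introtheo}

Part (2) excludes, in particular, the $\sqrt3\times\sqrt3$ color order on the kagome lattice discussed in \cite{HR}. Our rate falls short of the predicted one, which is $\log r$. We also do not prove that other boundary conditions lead to the same measure.

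\subsection{Method}

Section \ref{sec:turning} shows that a localized height forces the existence of loops with a positive fraction of the faces on each side. The use of two readings of the same local weights is in the spirit of Ray and Spinka \cite{RS}. Section \ref{sec:mirrors} provides the means to rule out such loops, by viewing the colors on the mirror as a state of a quantum spin chain. It adapts the twist argument of Lieb, Schultz, and Mattis \cite{LSM, AL}, with anticommuting rotations as in \cite{OT}; for the relation between loops and spin chains see \cite{AN}. Section \ref{sec:deloc} combines the two. We use neither positive association nor the Bethe ansatz.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n\in\{3,4\}$, and $c,C$ denote positive absolute constants.

\subsection{Graphs}

\begin{defi}
Let $G$ be a finite connected bipartite $n$-regular graph embedded in the oriented sphere, with multiple edges allowed. The \emph{curvature} of a face $x$ of length $l$ is
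$$
K(x)=1-\left(\tfrac12-\tfrac1n\right)l.
$$
The graph is \emph{convex} if $K\ge0$. A face with $K(x)>0$ is a \emph{cone face}.

A \emph{mirror} is the fixed circle of a reflection of the sphere preserving $G$, provided that this circle contains no vertex. It crosses $W$ edges and $W$ faces in alternation. A \emph{segment} is a set of consecutive faces along the mirror.
\end{defi}

\begin{rema}
By Euler's formula the total curvature is $2$. Face lengths are even, so a cone face has curvature at least $\frac13$. Hence a convex graph has at most six cone faces. From now on $G$ is convex and has a mirror.
\end{rema}

\subsection{Colorings and heights}

\begin{defi}
Let $\P$ be the uniform measure on proper edge $n$-colorings of $G$, which exist because $G$ is bipartite and regular. Let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis of $\R^n$, and let $\Lambda$ be the lattice generated by the vectors $\mathbf e_i-\frac1n(1,\dots,1)$.

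Direct each edge from black to white. The \emph{height function} $h$, from faces to $\Lambda$, is defined by
$$
h(\text{left face})-h(\text{right face})=\mathbf e_i-\tfrac1n(1,\dots,1)
$$
across each edge of color $i$. These increments sum to zero around every vertex, so $h$ is well defined up to an additive constant in $\Lambda$. Its coordinates are $h_1,\dots,h_n$. For an ordered pair of distinct colors $f=ij$, put $\alpha_f=\mathbf e_i-\mathbf e_j$ and $h_f=\langle h,\alpha_f\rangle\in\Z$. We use the norm $|v|=\max_f|\langle v,\alpha_f\rangle|$ on $\Lambda$.
\end{defi}

\subsection{Loops}

\begin{defi}\label{defi:loops}
Let $f=ij$. The edges of colors $i$ and $j$ form disjoint cycles, the \emph{$f$-loops}. Orient them so that the edges of color $i$ run from black to white. Then $h_f$ is larger by $1$ on the left of each $f$-loop than on its right, and does not change across other edges.

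To \emph{flip} a loop is to exchange its two colors, which reverses it. Let $\cF_f$ be the $\sigma$-algebra recording the coloring up to flips of $f$-loops. Segments and sample points are always chosen independently of the coloring, and we include them in $\cF_f$. Given $\cF_f$, the orientations of the $f$-loops are independent and uniform.

Fix a segment $I$. The regions into which the $f$-loops cut the sphere are the vertices of a tree. Choose, $\cF_f$-measurably, a \emph{root} region such that each component of its complement contains at most half of the faces of $I$. These components are the \emph{branches}. The \emph{ground height} $g_f$ is the value of $h_f$ on the root.

The \emph{interior} of an $f$-loop $\gamma$ is the side not containing the root. Let $\one_\gamma$ be its indicator, and let $p_\gamma\le\frac12$ be the fraction of $I$ that it contains. Put $\xi_\gamma=+1$ if the interior lies to the left of $\gamma$, and $\xi_\gamma=-1$ otherwise. Finally, put
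$$
p_f=\max_\gamma p_\gamma,\qquad Q_f=\sum_\gamma p_\gamma^2.
$$
\end{defi}

Given $\cF_f$, the $\xi_\gamma$ are independent uniform signs, and
\be\label{eq:decomp}
h=h^0+\tfrac12\alpha_f\sum_\gamma\xi_\gamma\one_\gamma,\qquad h_f=g_f+\sum_\gamma\xi_\gamma\one_\gamma,
\ee
where $h^0$ is $\cF_f$-measurable once $h$ is normalized to vanish at a face of the root. In particular, $\E(h_f(x)-h_f(y))^2$ is the expected number of $f$-loops separating $x$ from $y$.

We will often use the fact that a sum of $d$ independent uniform signs takes any given value with probability at most $(1+d)^{-1/2}$.

\begin{lemma}\label{lem:components}
For any faces $x,y$ and any $M\ge\max(L,1)$,
$$
\P\big(|h_{12}(x)-h_{12}(y)|\le L,\ |h(x)-h(y)|>2M\big)\le2(2L+1)M^{-1/2}.
$$
\end{lemma}

\begin{proof}
On this event $|h_{1j}(x)-h_{1j}(y)|>M$ for some $j\ge3$, so more than $M$ of the $1j$-loops separate $x$ from $y$. By (\ref{eq:decomp}), given $\cF_{1j}$, the difference $h_{12}(x)-h_{12}(y)$ is then a constant plus half a sum of more than $M$ independent signs.
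\end{proof}

\section{Turning numbers}\label{sec:turning}

\subsection{The local formula}

\begin{defi}
For a vertex $v$ of an oriented loop $\gamma$, let $a_v\in\{1,\dots,n-1\}$ be the number of corners at $v$ lying to the left of $\gamma$. The \emph{turning number} of $\gamma$ is
$$
\tau_\gamma=\sum_{v\in\gamma}\left(\frac12-\frac{a_v}n\right).
$$
It changes sign when $\gamma$ is reversed. Let $R_f$ be the sum of $\tau_\gamma$ over all $f$-loops.

Let $\Phi$ be the list of pairs consisting of $12$, taken twice, and of $1j$ and $j2$ for $3\le j\le n$. Note that $\sum_{f\in\Phi}\alpha_f=n\alpha_{12}$, and that $\langle\alpha_f,\alpha_{12}\rangle\in\{1,2\}$ for $f\in\Phi$.
\end{defi}

\begin{prop}\label{prop:local}
For every proper coloring:
\begin{enumerate}
\item Each loop has $|\tau_\gamma|\le1$, and $\tau_\gamma=\xi_\gamma$ if the interior of $\gamma$ contains no cone face.
\item $\sum_{f\in\Phi}R_f=0$.
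\end{enumerate}
\end{prop}

\begin{proof}
Suppose the open disk to the left of $\gamma$ contains $F_0$ faces, $E_0$ edges, and $V_0$ vertices. The total length of its faces equals both $2E_0+|\gamma|$ and $nV_0+\sum_va_v$. Its total curvature is therefore
$$
F_0-\tfrac12(2E_0+|\gamma|)+\tfrac1n\Big(nV_0+\sum_va_v\Big)=1-\tau_\gamma.
$$
This lies in $[0,2]$. If the interior has no cone face, it equals $0$ or $2$ according as the interior is on the left or on the right. This proves (1).

Fix a color $i$ and a vertex $v$. As $j$ runs over the other colors, the number $a_v$ for the $ij$-loop through $v$ takes each of the values $1,\dots,n-1$ once. Since $\sum_{a=1}^{n-1}(\frac12-\frac an)=0$, we get $\sum_{j\ne i}R_{ij}=0$. Subtracting the case $i=2$ from the case $i=1$, and using $R_{ji}=-R_{ij}$, gives (2).
\end{proof}

\begin{rema}
For $n=3$ the proof gives $R_{12}=R_{23}=R_{31}$. The weights $q^{R_{12}}$ are those of the fully packed loop model with loop weight $q+q^{-1}$; see \cite{Reshetikhin}. The sum rule below comes from differentiating at $q=1$ with an observable inserted.
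\end{rema}

\subsection{A sum rule}

\begin{defi}
Let $k\ge5$, and let $z_1,\dots,z_k$ be independent uniform faces of $I$, called the \emph{sample}. An $f$-loop is \emph{separating} if it has sample points on both sides. Let $N_f$ be the number of separating $f$-loops and $R'_f$ the sum of their turning numbers. Put
$$
\Sigma_f=\sum_{a=1}^k\big(h_f(z_a)-g_f\big).
$$
The \emph{star event} $\cS_f\in\cF_f$ is the event that no branch contains two sample points, and no branch contains both a sample point and a cone face. The \emph{good event} $\cG$ is the event that $\cS_f$ holds for all $f\in\Phi$ and that
\be\label{eq:cocycle}
g_{1j}+g_{j2}=g_{12}\qquad(3\le j\le n).
\ee
\end{defi}

The branches are disjoint, and at most six of them contain a cone face. A union bound therefore gives
\be\label{eq:star}
\P(\cS_f^c\mid\text{coloring},\,I)\le k^2\min(p_f,Q_f)+6kp_f.
\ee

\begin{prop}\label{prop:sumrule}
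On $\cS_f$ one has $R'_f=\Sigma_f$. Moreover, let $F$ be a function of $h(z_1),\dots,h(z_k)$ which is unchanged when the same element of $\Lambda$ is added to all of its arguments. Then
\be\label{eq:sumrule}
n\,\E[\Sigma_{12}F;\cS_{12}]=n\,\E[R'_{12}F;\cS_{12}\setminus\cG]-\sum_{f\in\Phi}\E[R'_fF;\cG^c].
\ee
\end{prop}

\begin{proof}
On $\cS_f$, the separating loops are those whose interior contains a sample point. Each such interior contains exactly one sample point and no cone face. So $R'_f=\Sigma_f$, by (\ref{eq:decomp}) and Proposition \ref{prop:local} (1).

Flipping a nonseparating loop negates its turning number and does not change $F$. Hence $\E[R_fF]=\E[R'_fF]$, and Proposition \ref{prop:local} (2) gives $\sum_{f\in\Phi}\E[R'_fF]=0$. On $\cG$ we have $\sum_{f\in\Phi}R'_f=\sum_{f\in\Phi}\Sigma_f=n\Sigma_{12}$, by (\ref{eq:cocycle}). Thus
$$
n\,\E[\Sigma_{12}F;\cG]=-\sum_{f\in\Phi}\E[R'_fF;\cG^c].
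$$
Adding the contribution of $\cS_{12}\setminus\cG$ to both sides gives (\ref{eq:sumrule}).
\end{proof}

\subsection{Five points}

We now choose $F$ so that the left side of (\ref{eq:sumrule}) is positive, while the right side can be estimated without any moment bounds. Put $\osc=\max_{a,b}|h(z_a)-h(z_b)|$.

\begin{prop}\label{prop:five}
Let $k=5$. For all $L\ge0$ and $\epsilon>0$ there are $M$ and $\delta>0$, independent of $G$ and of the law of $I$, such that
$$
\P(\osc\le M,\ \cG^c)\le\delta\qquad\text{implies}\qquad\P(0<\osc\le L)\le\epsilon.
$$
\end{prop}

\begin{proof}
Fix a strictly positive, rapidly decreasing function of the form $\varphi(t)=\E e^{\ii\zeta t}$, where $|\zeta|\le\frac1{100}$. For instance, take a smooth even probability density $\psi$ supported in $[-\frac1{200},\frac1{200}]$ and put $\varphi(t)=2\int_{1/2}^1\hat\psi(st)^2\,ds$. Define
$$
\chi^\perp=\prod_{a=2}^5\prod_{j=3}^n\varphi\big(h_j(z_a)-h_j(z_1)\big),\qquad
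\chi=\chi^\perp\prod_{a=2}^5\varphi\big(h_{12}(z_a)-h_{12}(z_1)\big),
$$
$$
F=\chi\,\sin\Big(\frac{2\pi}5\sum_{a=1}^5h_{12}(z_a)\Big),\qquad\beta=\E[\chi;\cG^c].
$$
Proposition \ref{prop:sumrule} applies to $F$. Since $h_{12},h_3,\dots,h_n$ determine $h$, we have $0<\chi\le\min(1,C(1+\osc)^{-8})$. In particular, the hypothesis gives $\beta\le\delta+CM^{-8}$.

\smallskip
\emph{Errors off the star event.} Let $f\in\Phi$ and condition on $\cF_f$. Writing each factor $\varphi$ as an expectation expresses $F$ as an average of sines of affine functions of the signs $\xi_\gamma$. A separating loop has $b\in\{1,2,3,4\}$ sample points in its interior. By (\ref{eq:decomp}), the coefficient of its sign differs from $\pi b\langle\alpha_f,\alpha_{12}\rangle/5$ by at most $\frac{12}{100}$, so it lies at distance at least $\frac12$ from $\pi\Z$. With $\rho=\cos\frac12$, it follows that
$$
\big|\E[R'_fF\mid\cF_f]\big|\le N_f\,\rho^{N_f-1}.
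$$
Use this when $N_f>\beta^{-1/2}$, and use $|R'_fF|\le N_f\chi$ otherwise. This gives
\be\label{eq:offstar}
\big|\E[R'_fF;\cS_f^c]\big|\le C\sqrt\beta.
\ee

\smallskip
\emph{Errors on the star event.} On $\cS_f$, given $\cF_f$, the variables $u_a=h_f(z_a)-g_f$ are independent, and $u_a$ is a sum of $d_a$ signs, where $\sum_ad_a=N_f$. For the next estimate, label them so that $d_1\le\dots\le d_5$. Since $|\Sigma_f|\le5|u_1|+4\,\osc$,
$$
\Sigma_f^2\chi\le C+Cu_1^2(1+|u_2-u_1|)^{-2}(1+|u_3-u_1|)^{-2}.
$$
The conditional expectation of the right side is at most $C+Cd_1(1+d_2)^{-1/2}(1+d_3)^{-1/2}$, which is bounded. By Cauchy--Schwarz,
\be\label{eq:onstar}
\big|\E[R'_fF;\cS_f\setminus\cG]\big|\le\E[\Sigma_f^2\chi;\cS_f]^{1/2}\sqrt\beta\le C\sqrt\beta.
\ee
Together, (\ref{eq:sumrule}), (\ref{eq:offstar}), and (\ref{eq:onstar}) give $\E[\Sigma_{12}F;\cS_{12}]\le C\sqrt\beta$.

\smallskip
\emph{The main term.} Take $f=12$, and note that $\chi^\perp$ is $\cF_{12}$-measurable. Let $\zeta_2,\dots,\zeta_5$ be independent copies of $\zeta$. Put $\theta_a=\frac{2\pi}5+\zeta_a$ for $a\ge2$, and $\theta_1=\frac{2\pi}5-\sum_a\zeta_a$. Since $g_{12}$ is an integer, $F=\chi^\perp\E_\zeta\sin(\sum_a\theta_au_a)$. Hence on $\cS_{12}$,
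$$
\E[\Sigma_{12}F\mid\cF_{12}]=\chi^\perp\,\E_\zeta\Big[\Big(\sum_ad_a\tan\theta_a\Big)\prod_a(\cos\theta_a)^{d_a}\Big]\ge\chi^\perp c^{N_{12}}\one_{\{N_{12}\ge1\}},
$$
because every $\theta_a$ lies in a fixed compact subset of $(0,\frac\pi2)$.

Let $\mathcal A$ be the event that $\osc\le L$ and $h_{12}$ is not constant on the sample. On $\mathcal A$ we have $N_{12}\ge1$ and $\chi^\perp\ge\chi\ge c_L>0$. For any $N\ge1$ we split $\mathcal A$ into three parts:
\begin{gather*}
\P(\mathcal A\setminus\cS_{12})\le\beta/c_L,\qquad
\P(\mathcal A,\cS_{12},N_{12}>N)\le(2L+1)\sqrt{5/N},\\
\P(\mathcal A,\cS_{12},N_{12}\le N)\le Cc_L^{-1}c^{-N}\sqrt\beta.
\end{gather*}
The second bound holds because some $d_a$ exceeds $N/5$. By color symmetry, $\P(0<\osc\le L)\le6\,\P(\mathcal A)$. It remains to take $N$ large, and then $M$ large and $\delta$ small.
\end{proof}

\section{Mirrors}\label{sec:mirrors}

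\subsection{The spin chain}

\begin{defi}
Let $\cH$ be the Hilbert space with an orthonormal basis indexed by all assignments $Y$ of colors to the $W$ edges crossing the mirror. Let $\Omega\in\cH$ be the unit vector whose coordinate $\Omega(Y)$ is proportional to the number of proper extensions of $Y$ to one hemisphere. By the reflection symmetry, $\Omega(Y)^2$ is the probability of $Y$. Functions of $Y$ act on $\cH$ by multiplication, so $\|u\Omega\|^2=\E|u|^2$ for such a function $u$.

Decompose $\cH$ into \emph{sectors} by fixing the set $T$ of mirror edges colored $1$ or $2$, together with the colors of the other mirror edges. A sector is $(\C^2)^{\otimes T}$. The basis vectors $|\pm\rangle$ at $e\in T$ are labeled by the increment of $h_{12}$ across $e$ as one travels along the mirror. Number the edges of $T$ in order. For the $t$-th edge $e$ define
$$
Z_e|\pm\rangle=\pm|\pm\rangle,\qquad X_e|\pm\rangle=(-1)^t|\mp\rangle,
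$$
and put $Z_e=X_e=0$ for $e\notin T$. The operators $\sum_eX_e$ and $\sum_eZ_e$ generate a unitary action of $\SU_2$ on each sector, which is a tensor product of two-dimensional representations.
\end{defi}

\begin{prop}\label{prop:singlet}
The vector $\Omega$ is $\SU_2$-invariant.
\end{prop}

\begin{proof}
Group the colorings of the hemisphere according to the positions of the colors other than $1$ and $2$. The remaining edges form closed loops, and disjoint arcs which pair up the edges of $T$. Each arc can be oriented in either direction, and the increments at its two ends are opposite. So each group contributes a multiple of the tensor product, over the arcs, of $|{+-}\rangle+|{-+}\rangle$. The arcs do not cross, so the ends $e,e'$ of an arc have positions of opposite parity. Hence both $Z_e+Z_{e'}$ and $X_e+X_{e'}$ annihilate this vector.
\end{proof}

\subsection{Integrality of centers}

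\begin{defi}
A \emph{center} is a rule $\m$ assigning a real number to each finitely supported probability measure on $\Z$, which commutes with integer translations and with $a\mapsto-a$. For a segment $J$, let $\m_J$ be the center of the empirical distribution of $h_{12}$ on $J$.
\end{defi}

\begin{exam}\label{exam:centers}
The mean is a center. So is the \emph{robust center} of $\nu$, defined as the unique zero of
$$
t\longmapsto\sum_a\nu(a)\arctan(a-t).
$$
This function is strictly decreasing and $1$-Lipschitz. The robust center is defined for every probability measure on $\Z$, and is continuous in total variation.
\end{exam}

The next result says that if neighboring segments have nearly the same center, then that center is nearly an integer.

\begin{prop}\label{prop:commutator}
Let $J_1,J_2,J_3,J_4$ be consecutive disjoint segments, let $\m$ be a center, and let $\Psi\in\cH$ be $\SU_2$-invariant. Then
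$$
\big\|(e^{2\pi\ii\m_{J_2}}-1)\Psi\big\|\le2\big\|(e^{\pi\ii(\m_{J_4}-\m_{J_2})}-1)\Psi\big\|+2\big\|(e^{\pi\ii(\m_{J_3}-\m_{J_1})/2}-1)\Psi\big\|.
$$
\end{prop}

\begin{proof}
Say that a mirror edge is inside $J$ if it lies between two faces of $J$. If $J$ precedes $J'$, we can write
$$
\m_{J'}-\m_J=A_J+\sum_{e\text{ between }J\text{ and }J'}Z_e+B_{J'},
$$
where $A_J=h_{12}(\text{last face of }J)-\m_J$ and $B_{J'}=\m_{J'}-h_{12}(\text{first face of }J')$. By the definition of a center, $A_J$ and $B_J$ are odd functions of the operators $Z_e$ with $e$ inside $J$.

Choose $w\in\SU_2$ with $wZ_ew^{-1}=X_e$ for all $e$, and put
$$
U=e^{\pi\ii(\m_{J_4}-\m_{J_2})},\qquad V=w\,e^{\pi\ii(\m_{J_3}-\m_{J_1})/2}\,w^{-1}.
$$
We work in one sector. There each $e^{\pi\ii Z_e}$ is a scalar, so $U=\pm e^{\pi\ii A_{J_2}}e^{\pi\ii B_{J_4}}$. The operator $V$ acts trivially on the edges inside $J_4$. On each edge of $T$ inside $J_2$ it acts by the tensor factor $e^{\pi\ii X_e/2}=\ii X_e$, which anticommutes with $Z_e$. So conjugation by $V$ fixes $B_{J_4}$ and negates $A_{J_2}$. Since $h_{12}$ is integer-valued,
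$$
VUV^{-1}U^{-1}=e^{-2\pi\ii A_{J_2}}=e^{2\pi\ii\m_{J_2}}.
$$
As $U$ and $V$ are unitary, this operator moves $\Psi$ by at most $2\|(U-1)\Psi\|+2\|(V-1)\Psi\|$. Finally, $w\Psi=\Psi$, so the conjugation by $w$ can be dropped from the last norm.
\end{proof}

\section{Delocalization}\label{sec:deloc}

\subsection{Stationary heights}

For a segment $J$, let $\nu_J$ be the empirical distribution of $h$ on $J$, regarded as an element of $\ell^2(\Lambda)$. The following dichotomy is standard, and we include its short proof.

\begin{lemma}\label{lem:dichotomy}
Let $h:\Z\to\Lambda$ have stationary increments, with $h(0)=0$. Then $\nu_{[0,\ell)}$ converges in $L^2(\P;\ell^2(\Lambda))$ to a limit $\nu$, which is almost surely either zero or a probability measure.
\end{lemma}

\begin{proof}
Let $S$ be the shift of the sequence of increments. The operator $(\mathcal U\phi)(v)=(\phi\circ S)(v-h(1))$ is unitary on $L^2(\P;\ell^2(\Lambda))$, and $\mathcal U^x\delta_0=\delta_{h(x)}$. The mean ergodic theorem gives the convergence, with $\mathcal U\nu=\nu$. In particular, $\{\nu\ne0\}$ is shift-invariant. On this event, let $g$ be the lexicographically first point where $\nu$ is maximal. Then $h(x)-g=-g\circ S^x$ is a stationary sequence in $\Lambda$. By Birkhoff's theorem its limiting frequencies sum to one.
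\end{proof}

\subsection{Proof of Theorem \ref{theo:deloc}}

Suppose the theorem fails along graphs $G_s$ and segment lengths $r_s\to\infty$. By Lemma \ref{lem:components}, $|h(x)-h(y)|$ is then bounded with probability bounded below. So $\E\|\nu_J\|_2^2$ is bounded below for a random segment $J$ of length $r_s$. Cutting $J$ into pieces and using convexity, we get the same lower bound, asymptotically, for random segments of any fixed length.

Number the faces of the mirror from a uniformly random origin, and set $h(0)=0$. The increments of $h$ are stationary and take finitely many values, so we may assume that they converge in law. Apply Lemma \ref{lem:dichotomy} to the limit. By the previous paragraph, the event $\cT=\{\nu\ne0\}$ has positive probability.

Let $\ell=\ell_s\to\infty$ so slowly that $G_s$ and the limit can be coupled to have the same heights on $[0,4\ell)$ with probability tending to one. Split this interval into segments $J_1,\dots,J_4$ of length $\ell$, and put $I=J_2$. All limits below are in probability as $s\to\infty$. Since $\nu_{J_a}=a\nu_{[0,a\ell)}-(a-1)\nu_{[0,(a-1)\ell)}$, we have the following.
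\begin{itemize}
\item On $\cT$, each $\nu_{J_a}$ converges to $\nu$ in total variation.
\item Off $\cT$, $\|\nu_I\|_2\to0$. By Lemma \ref{lem:components}, $|h_{12}(x)-h_{12}(y)|\to\infty$ for independent uniform $x,y\in I$.
\end{itemize}

\subsubsection{The center is an integer}

Let $\m$ be the robust center. We claim that
\be\label{eq:integer}
\mathrm{dist}(\m_I,\Z)\to0\quad\text{on }\cT.
\ee
To apply Proposition \ref{prop:commutator} we need an invariant vector which detects $\cT$.

Take independent uniform $x,y\in I$ and put $\Delta=h_{12}(y)-h_{12}(x)$. Fix the origin and $x,y$ for the moment. Up to sign, $\Delta$ is the sum of $Z_e$ over the edges between $x$ and $y$. Let $\lambda$ be the operator giving the highest weight for the action of $\SU_2$ on these edges. It commutes with $\Delta$ and with the full action, so $\Psi=\one_{\{\lambda\le L\}}\Omega$ is invariant.

Consider the joint law of $\lambda$ and $\Delta$ in the state $\Omega$. By Proposition \ref{prop:singlet} and Schur's lemma, given $\lambda$ the value of $\Delta$ is uniform on $\{-\lambda,-\lambda+2,\dots,\lambda\}$. If $\lambda\ge1$, then $|\Delta|>\lambda/2$ with conditional probability at least $\frac13$. So for $L'>L$,
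$$
\big\|\Psi-\one_{\{|\Delta|\le L\}}\Omega\big\|^2=\big\|\one_{\{\lambda>L,\ |\Delta|\le L\}}\Omega\big\|^2\le3\,\P\big(L/2<|\Delta|\le L'\big)+\frac{L+1}{L'}.
$$
Average over the origin and $x,y$. Let $s\to\infty$, then $L'\to\infty$, and then $L\to\infty$. Since $\Delta$ is tight on $\cT$ and diverges off $\cT$, the right side tends to zero. For the same reason, so does the probability that $\one_{\{|\Delta|\le L\}}\ne\one_\cT$. Proposition \ref{prop:commutator} therefore gives
\begin{multline*}
\E\big[|e^{2\pi\ii\m_I}-1|^2;\cT\big]^{1/2}\le2\,\E\big[|e^{\pi\ii(\m_{J_4}-\m_{J_2})}-1|^2;\cT\big]^{1/2}\\
+2\,\E\big[|e^{\pi\ii(\m_{J_3}-\m_{J_1})/2}-1|^2;\cT\big]^{1/2}+o(1).
\end{multline*}
On $\cT$ the four centers have the same limit. This proves (\ref{eq:integer}).

\subsubsection{No loop divides the segment}

We claim that
\be\label{eq:small}
p_f\to0\quad\text{on }\cT,\text{ for every }f.
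\ee
By color symmetry we may take $f=13$. Fix $0<\eta\le\frac14$. Let $\mathcal E_L$ be the event that some interval of length $L$ contains $h_{12}(z)$ for a fraction at least $1-\eta$ of the faces $z\in I$. On this event, $\m_I$ lies within distance $1$ of that interval.

Suppose that $\mathcal E_L$ holds and $p_{13}\ge2\eta$. Flip a $13$-loop $\gamma$ with $p_\gamma=p_{13}$, chosen $\cF_{13}$-measurably. This operation preserves $\P$, and the new coloring satisfies $\mathcal E_{L+1}$. It adds $\pm\one_\gamma$ to $h_{12}$; say the sign is $+$.

On each side of $\gamma$ lies a fraction at least $\eta$ of $I$ whose old heights are in the interval. Put $\delta=\eta/(1+(L+2)^2)$. For the new heights, the function in Example \ref{exam:centers} is at least $\delta$ at $t=\m_I$, and at most $-\delta$ at $t=\m_I+1$. So the new center lies in $[\m_I+\delta,\m_I+1-\delta]$, and one of the two centers is at distance at least $\delta/2$ from $\Z$. Hence
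$$
\P(\mathcal E_L,\ p_{13}\ge2\eta)\le2\,\P\big(\mathcal E_{L+1},\ \mathrm{dist}(\m_I,\Z)\ge\delta/2\big).
$$
The right side tends to zero, by (\ref{eq:integer}) and because $\P(\mathcal E_{L+1}\setminus\cT)\to0$. Also, $\limsup_s\P(\cT\setminus\mathcal E_L)\to0$ as $L\to\infty$. This proves (\ref{eq:small}).

\subsubsection{The ground heights agree}

Let $\pi_f(v)=v-(\langle v,\alpha_f\rangle-g_f)\alpha_f$ be the reflection in the hyperplane $\langle v,\alpha_f\rangle=g_f$. It fixes the heights on the root. Flipping all the $f$-loops of one branch applies $\pi_f$ to the heights in that branch. So, given $\cF_f$, the difference $\nu_I-\pi_f\nu_I$ is a sum of independent terms of mean zero, one for each branch. A branch containing a fraction $p$ of $I$ gives a term of squared norm at most $2p^2$. Thus
$$
\E\big[\|\nu_I-\pi_f\nu_I\|_2^2\mid\cF_f\big]\le2p_f,
$$
and (\ref{eq:small}) gives $\|\nu_I-\pi_f\nu_I\|_2\to0$ on $\cT$.

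The map $\pi_{12}\pi_{1j}\pi_{12}$ is the reflection in the hyperplane $\langle v,\alpha_{j2}\rangle=g_{12}-g_{1j}$. If (\ref{eq:cocycle}) fails for $j$, then $\pi_{j2}\pi_{12}\pi_{1j}\pi_{12}$ is therefore a nonzero translation. A probability measure that differs from a nonzero translate of itself by at most $\epsilon$ at every point has no atom larger than $\sqrt{2\epsilon}$, as one sees by summing along an orbit. On $\cT$ the largest atom of $\nu_I$ has a positive limit. So the probability that $\cT$ holds and (\ref{eq:cocycle}) fails tends to zero.

\subsubsection{Conclusion}

Take a sample of five faces of $I$. By (\ref{eq:star}), (\ref{eq:small}), and the last step, $\P(\cT\setminus\cG)\to0$. Off $\cT$ we have $\osc\to\infty$. So $\P(\osc\le M,\cG^c)\to0$ for every $M$, and Proposition \ref{prop:five} gives
$$
\P(0<\osc\le L)\to0\quad\text{for every }L.
$$
But adjacent faces have different heights, so $\nu$ has no atom larger than $\frac12$. On $\cT$, the variable $\osc$ is therefore tight, and is nonzero with limiting conditional probability at least $\frac12$. This contradicts $\P(\cT)>0$. \qed

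\subsection{Proof of Theorem \ref{theo:rate}}

Let $D(r)$ be the expectation in the theorem, so that $D(2)=\frac1n$. Fix $2\le\ell\le W/4$, and let $J_1,\dots,J_4$ be consecutive segments of length $\ell$ at a uniformly random position. Put $I=J_2$, and now let $\m$ be the mean. Since $D(\ell)$ is twice the expected empirical variance of $h_{12}$ on $I$,
$$
v:=D(2\ell)-D(\ell)=\tfrac12\,\E(\m_{J_2}-\m_{J_1})^2.
$$
Writing $D=D(\ell)$, we will show that
\be\label{eq:increment}
v\ge c(1+D)^{-6}.
\ee

Proposition \ref{prop:commutator} with $\Psi=\Omega$ gives $1-\E\cos(2\pi\m_I)\le Cv$. On the other hand, by (\ref{eq:decomp}),
$$
\big|\E[e^{2\pi\ii\m_I}\mid\cF_{13}]\big|=\prod_\gamma\cos(\pi p_\gamma)\le e^{-\pi^2Q_{13}/2},
$$
where the product is over $13$-loops. By color symmetry, $\E\min(1,Q_f)\le Cv$ for every $f$.

The mean of $h_f$ on $I$ is $g_f+\sum_\gamma\xi_\gamma p_\gamma$. By Chebyshev's inequality, it differs from $g_f$ by less than $\frac13$ except with probability $Cv$. The means are additive in $f$ and the $g_f$ are integers, so (\ref{eq:cocycle}) fails with probability at most $Cv$. Since $p_f\le\min(1,Q_f)^{1/2}$, the bound (\ref{eq:star}) gives, for a sample of size $k$,
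\be\label{eq:bad}
\P(\cG^c)\le\min\big(1,\ Ck^2v+Ck\sqrt v\big)\le Ck\sqrt v.
\ee

Take $k=\lceil400(1+D)\rceil$ and $\theta=2\pi/k$. Apply Proposition \ref{prop:sumrule} to
$$
F=\sin\Big(\theta\sum_ah_{12}(z_a)\Big)=\sin(\theta\Sigma_{12}).
$$
Every separating loop separates $z_1$ from another sample point, so $\E(R'_f)^2\le\E N_f\le kD$. On $\cS_{12}$, given $\cF_{12}$, the variable $\Sigma_{12}$ is a sum of $N_{12}$ independent signs. By (\ref{eq:sumrule}), Cauchy--Schwarz, and (\ref{eq:bad}),
\be\label{eq:ratemain}
\E\big[N_{12}\sin\theta\,(\cos\theta)^{N_{12}-1};\cS_{12}\big]\le C\big(kD\,\P(\cG^c)\big)^{1/2}\le Ck^{3/2}v^{1/4}.
\ee

We bound the left side from below. With probability at least $\frac16$, colors $1$ and $2$ occupy at least half of the $\ell-1$ mirror edges inside $I$. In that case $h_{12}\ne g_{12}$ on at least $\ell/8$ faces of $I$. So with probability at least $\frac1{96}$, there are at least $k/16$ sample points with $h_{12}\ne g_{12}$. On $\cS_{12}$ this implies $N_{12}\ge k/16$.

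By Markov's inequality, $\P(N_{12}>k^2)\le\frac1{400}$. We may also assume that $\P(\cG^c)\le\frac1{400}$, since otherwise (\ref{eq:increment}) follows from (\ref{eq:bad}). Then, with probability at least $\frac1{200}$, the event $\cS_{12}$ holds and $k/16\le N_{12}\le k^2$. There the integrand in (\ref{eq:ratemain}) is at least $c$, and elsewhere it is nonnegative. Hence $v\ge ck^{-6}$, which is (\ref{eq:increment}).

By (\ref{eq:increment}), the quantity $(1+D(\ell))^7$ increases by at least $c$ each time $\ell$ doubles. Since $D(2)=\frac1n$, we get $D(2^t)\ge ct^{1/7}$ whenever $2\le2^t\le W/2$. Finally, $D(r)\ge\frac14D(2^t)$ for $2^t\le r<2^{t+1}$. \qed

\section{Examples}\label{sec:examples}

\subsection{Capped cylinders}

\begin{exam}
Roll $2H$ rows of equilateral triangles into a tube of circumference $W=3m$. Close both ends, symmetrically, with an equilateral triangle of side $m$ subdivided into unit triangles. Six vertices have degree $4$ and all others have degree $6$. The dual graph is convex with $n=3$, and the middle circle of the tube is a mirror.
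\end{exam}

\begin{exam}
Glue two $m\times2H$ rectangles of unit squares along their boundaries. Four vertices have degree $2$ and all others have degree $4$. The dual graph is convex with $n=4$, and the middle circle is a mirror of length $W=2m$.
\end{exam}

\subsection{The infinite honeycomb and square grid}

In both examples, the transfer matrix across two rows has the form $A^{\mathsf T}A$, by the reflection symmetry. So as $H\to\infty$ through even values, $\Omega$ converges to an eigenvector of this matrix with positive eigenvalue. The coloring near the mirror then converges in law to a coloring of the infinite cylinder, and the limit is invariant under the shift by two rows.

Average this law over the rotations of the cylinder and over the shift by one row. Let $\mu$ be any subsequential limit as $m\to\infty$. It is invariant under translations and under permutations of the colors. It is a Gibbs measure, meaning that it is conditionally uniform in every finite region, because the approximating measures have this property.

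\subsubsection{Proof of Theorem \ref{theo:lattice}}

(1) It suffices to work before averaging over the shift by one row. Theorems \ref{theo:deloc} and \ref{theo:rate} then pass to the limit on every second row, and the variance bound follows.

Let $J$ be a segment of such a row and let $x$ be any face. Consider the fraction of $y\in J$ with $|h_{12}(y)-h_{12}(x)|\le L$. Its square is at most the fraction of pairs in $J$ whose values of $h_{12}$ differ by at most $2L$. By Theorem \ref{theo:deloc}, its expectation tends to zero as $|J|\to\infty$, uniformly in $x$. The same holds for the other rows, since $h_{12}$ is $1$-Lipschitz. Now average over rows.

(2) Put $s_e=\one_{\{\omega(e)=1\}}-\one_{\{\omega(e)=2\}}$. By color symmetry,
\be\label{eq:edgecorr}
\E[s_es_{e'}]=\tfrac2{n-1}\Big(\P(\omega(e)=\omega(e'))-\tfrac1n\Big).
\ee
On a finite graph, $\E[s_es_{e'}\mid\cF_{12}]=0$ unless $e$ and $e'$ lie on the same $12$-loop. In that case $|h_{12}(x)-h_{12}(y)|\le1$ for any faces $x,y$ adjacent to $e,e'$ respectively. So $|\E[s_es_{e'}]|\le\P(|h_{12}(x)-h_{12}(y)|\le1)$.

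For $n=3$, identify the edge colors with the nonzero elements of $(\Z/2\Z)^2$, so that they are the increments of $\sigma$. Expanding in characters gives
$$
\P(\sigma(x)=\sigma(y))-\tfrac14=\tfrac34\,\E(-1)^{h_{12}(x)-h_{12}(y)}.
$$
Flipping a $13$-loop which separates $x$ from $y$ changes the sign inside this expectation. So the expectation is at most $\P(h_{13}(x)=h_{13}(y))$ in absolute value. Both inequalities pass to $\mu$, and (2) follows from (1).

(3) Suppose the sums are all finite for some $\alpha\in(0,1]$. Restrict $h_{12}$ to a copy of $\Z^2$ generated by a horizontal and a vertical translation preserving the bipartition. Its two increment fields are stationary with mean zero. By (\ref{eq:edgecorr}), their spectral densities $\phi_1,\phi_2$ are H\"older continuous of order $\alpha$.

Put $b_i(t)=|e^{\ii t_i}-1|^2$. The increments come from a single function, so $b_2\phi_1=b_1\phi_2$. It follows that $\phi_1$ vanishes on $\{t_1=0\}$ and $\phi_2$ vanishes on $\{t_2=0\}$. In particular both vanish at the origin, and
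$$
\frac{\phi_1}{b_1}=\frac{\phi_1+\phi_2}{b_1+b_2}=O(|t|^{\alpha-2})
$$
is integrable. The variance of a horizontal height difference over $a$ steps is $\int|e^{\ii at_1}-1|^2\phi_1/b_1$, which is then bounded in $a$. This contradicts (1). \qed

\end{document}
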